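\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\GL}{GL}
\newcommand\fg{\mathfrak g}
\newcommand\fm{\mathfrak m}
\newcommand\ft{\mathfrak t}
\newcommand\fz{\mathfrak z}
\newcommand\fa{\mathfrak a}
\newcommand\fj{\mathfrak j}
\newcommand\cO{\mathcal O}
\newcommand\cH{\mathcal H}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cN{\mathcal N}
\newcommand\cS{\mathcal S}
\newcommand\bZ{\mathbb Z}
\newcommand\bQ{\mathbb Q}
\newcommand\bC{\mathbb C}
\newcommand\eps{\varepsilon}
\newcommand\sm{\smallsetminus}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
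\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Induction from twisted Levi subgroups of $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an analogue of Lusztig induction from arbitrary, possibly wildly ramified, twisted Levi subgroups of a reductive group over a $p$-adic field. It is defined in large depth, for every $p$ and over $\overline{\bZ}[1/p]$, and it is an equivalence of categories. We prove that these equivalences and character twists build the whole category of smooth representations out of finitely many pieces of bounded depth. We compute their effect on characters and formal degrees, and deduce a rationality theorem and a growth law for the discrete series.
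\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a finite extension of $\bQ_p$, and let $G$ be the group of points of a connected reductive group over $k$. Chan and Ivanov \cite{CI} attach to a character of an unramified maximal torus a virtual representation of a parahoric subgroup of $G$. They show that it is irreducible up to sign for generic characters, and they evaluate its trace on very regular elements. The problem behind their work is to construct all representations of $G$. For a finite reductive group the corresponding problem is solved in two steps. First, Lusztig induction from twisted Levi subgroups, which is an equivalence of categories on sufficiently generic series \cite{BR}, reduces everything to a short list of series. Then these series are studied one by one. In this paper we carry out the first step for $G$. We make no assumption on $p$, on the splitting field of $G$, or on that of its twisted Levi subgroups.

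More precisely, let $\Rep(G)$ be the category of smooth representations of $G$ over $R=\overline{\bZ}[1/p]$. Our equivalences extend to every $R$-algebra, so they cover complex, $\ell$-adic and $\ell$-modular coefficients for $\ell\neq p$. Fix a uniformizer $\varpi$, an additive character $\psi$, and an invariant form $\langle\,,\rangle$ on the Lie algebra $\fg$. Let $X\in\fg$ be semisimple with centralizer $M$. For a suitable lattice $\Lambda\subset\fg$ and integers $n\gg b\gg0$, consider the character
\[
\exp(\varpi^{2n-b}\Lambda)\to R^\times,\qquad \exp(y)\mapsto\psi(\varpi^{-2n}\langle X,y\rangle).
\]
We show that the representations generated by their eigenvectors for this character form a direct factor $\Rep_n(G,\cC)$ of $\Rep(G)$. Here $\cC$ is an invariant neighbourhood of $X$, determined by $\Lambda$ and $b$. The same construction in $M$ gives a direct factor $\Rep_n(M,\cC_M)$ of $\Rep(M)$.

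\begin{thm}[cf.\ Theorem \ref{thm:functor}]\label{thm:A}
There is an equivalence of categories
\[
I_M^G\colon\Rep_n(M,\cC_M)\xrightarrow{\ \sim\ }\Rep_n(G,\cC).
\]
On irreducible complex representations it preserves unitarity, and it preserves supercuspidality if $M$ is elliptic. If $M$ has compact center, it preserves square-integrability and multiplies formal degrees by $|\det(\varpi^{-2n}\ad X\,|\,\fg/\fm)|^{1/2}$.
\end{thm}

Theorem \ref{thm:A} comes from an isomorphism of Hecke algebras (Theorem \ref{thm:hecke}) of the kind found by Howe and Moy \cite{HM} for $\GL_N$. We use Howe's Kirillov theory \cite{Howe77}, organized as a calculus with a small parameter in the manner of \cite{NV}, and Harish-Chandra's descent \cite{HC}. Two points let us dispense with tameness. First, we normalize the isomorphism by the Weil representation of the $p$-adic symplectic space $\fg/\fm$, as in Duflo's orbit method \cite{Duflo}. Unlike the Weil representations over the residue field in \cite{Yu}, it carries an action of all of $M$. Second, multiplicativity has to be checked only against a compact set of generators which does not depend on the depth, and this check takes place in a Heisenberg group. No comparison of the buildings of $M$ and $G$ is needed.

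Our main result is that these functors account for everything outside a finite list.

\begin{thm}[cf.\ Theorem \ref{thm:exhaustion}]\label{thm:B}
There are finitely many categories, each a direct factor of bounded depth of $\Rep(M)$ for some twisted Levi subgroup $M\subseteq G$, with the following property. The category $\Rep(G)$ is a direct product of subcategories, each of which is obtained from one of them by character twists and functors as in Theorem \ref{thm:A}.
\end{thm}

In particular, up to twist, all but finitely many irreducible complex supercuspidal representations of $G$ have the form $I_M^G(\sigma)$ with $M\neq G$ elliptic and $\sigma$ supercuspidal. It also follows that the length of the reduction modulo $\ell$ of an irreducible $\ell$-adic representation is bounded in terms of $G$ alone (Corollary \ref{cor:modl}).

The next result shows that $I_M^G$ acts on characters as Lusztig induction does. Let $\Theta_\omega$ be the character of the Weil representation of $M$ attached to $\fg/\fm$.

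\begin{thm}[cf.\ Theorem \ref{thm:traces}]\label{thm:C}
Let $\Xi$ be a compact set of regular semisimple elements of $G$. If $n$ is large, then for every irreducible complex $\sigma$ in $\Rep_n(M,\cC_M)$ and every $\gamma\in\Xi$,
\[
\Theta_{I_M^G(\sigma)}(\gamma)=\sum_{\substack{g\in G/M\\ g^{-1}\gamma g\in M}}\Theta_\omega(g^{-1}\gamma g)\,\Theta_\sigma(g^{-1}\gamma g).
\]
\end{thm}

If $M$ is an unramified torus and $\gamma$ is very regular, then $\Theta_\omega$ has absolute value one and the formula has the shape of \cite[Theorem 1.2]{CI}.

The decomposition in Theorem \ref{thm:B} is periodic in the depth, so it can be used to count representations.

\begin{thm}[cf.\ Theorem \ref{thm:zeta}]\label{thm:D}
Let $G$ be semisimple, and let $d(\pi)$ denote the formal degree. The sum $\sum_\pi d(\pi)^{-s}$ over the discrete series of $G$ is a finite sum of terms $a^{-s}f(q^{-s})$, with $a>0$ and $f$ a rational function. If $G$ is absolutely almost simple with Coxeter number $h$, then for large $x$ the number of discrete series with $d(\pi)\le x$ lies between two positive multiples of $x^{2/h}$.
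\end{thm}

Here $q$ is the order of the residue field. For compact $p$-adic groups, rationality theorems of this form go back to Jaikin-Zapirain \cite{JZ}. The exponent $2/h$ was found by Larsen and Lubotzky \cite{LL} for compact Lie groups and for norm one groups of division algebras.

When $G$ splits over a tame extension and $p$ does not divide the order of the Weyl group, sharper results are known. Yu's supercuspidal representations \cite{Yu} are then exhaustive \cite{Kim,Fintzen}, and every block is equivalent to a block of depth zero. The latter is due to Adler, Fintzen, Mishra and Ohara \cite{AFMO} over $\bC$ and to Dat and Fintzen \cite{DF} over $R$. For small $p$, Fintzen and Schwein \cite{FS} construct supercuspidal representations from tame twisted Levi subgroups, and Liu, Nie and Yu \cite{LNY} construct them geometrically from unramified tori. The construction of \cite{CI} has also been extended to unramified twisted Levi subgroups \cite{Chan} and to tame tori \cite{IN}. These works do not treat wildly ramified subgroups and give no exhaustion theorem for small $p$. For arbitrary $G$, Lapid and Shusterman \cite{LS} use characters of congruence subgroups to find the limiting Plancherel mass of the discrete series.

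Our bound on the depth comes from a compactness argument and is not explicit, and we do not describe the finitely many remaining categories. The proofs use that $k$ has characteristic zero. We expect $I_M^G$ to realize Langlands functoriality for an embedding ${}^LM\to{}^LG$, but we do not prove this.

\section{Preliminaries}

\subsection{Notation}
Let $\cO$ be the ring of integers of $k$. The character $\psi\colon k\to R^\times$ is taken to be trivial on $\cO$ and non-trivial on $\varpi^{-1}\cO$. We regard $R$ as a subring of $\bC$. Algebraic groups over $k$ are identified with their groups of $k$-points. A twisted Levi subgroup $M$ of $G$ is a $k$-subgroup which becomes a Levi subgroup over $\overline k$. It is elliptic if $Z(M)/Z(G)$ is compact. The centralizer of a semisimple element of $\fg$ is a twisted Levi subgroup.

We write $\fz$ for the center of $\fg$ and $gY$ for the adjoint action. The form $\langle\,,\rangle$ is symmetric and non-degenerate, and $\Lambda^\vee$ denotes the dual of a lattice $\Lambda$. We fix a faithful matrix representation of $G$ and let $\sr(Y)$ be the spectral radius of $Y\in\fg$ in it. This is a continuous invariant function which vanishes exactly on the nilpotent elements. Twisted Levi subgroups inherit the form and the representation.

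Let $Y_s$ be the semisimple part of $Y$. The Jacobson--Morozov theorem gives a $k$-cocharacter $\nu$ of $G$ with
\begin{equation}\label{eq:JM}
\lim_{t\to0}\nu(t)Y=Y_s.
\end{equation}
So a closed invariant set containing $Y$ contains $Y_s$, and an open invariant set containing $Y_s$ contains $Y$.

Let $\cH(G)$ be the algebra of locally constant, compactly supported, $R$-valued measures on $G$, with its antilinear anti-involution $*$. Integrals over lattices and pro-$p$ groups have total mass one. The \emph{idempotent of} a smooth character $\chi$ of an open pro-$p$ subgroup $J$ is $\int_J\chi(j)^{-1}j\,dj$. We write $f\preceq f'$ if $f=\sum_ix_if'x_i^*$ for finitely many $x_i\in\cH(G)$. This relation is transitive. For self-adjoint idempotents it holds if $f=ff'$, or if $f$ is $G$-conjugate to $f'$.

Representations over an $R$-algebra $R'$ are the $R'$-module objects of $\Rep(G)$. Hence $R$-linear equivalences extend to $R'$, compatibly with change of scalars.

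\medskip
\noindent\textbf{Convention.} Every statement involving $n$ is asserted for all $n$ which are large in terms of the data fixed before $n$. The bound never depends on a representation. The letter $c$ denotes constants which are independent of $n$ and of the integer $b$ introduced below.

\subsection{Lattices}\label{sec:lattices}
The exponential map is defined, injective and equivariant on the invariant set $\{\sr(y)<|p|\}$. Call a lattice $\fa\subset\fg$ \emph{small} if its elements have entries in $p^2\cO$ and $[\fa,\fa]\subset p^2\fa$. Then $\exp\fa$ is an open pro-$p$ subgroup, and the Campbell--Hausdorff series on $\fa$ is $y+y'$ plus $p$ times an integral power series. Consequently, for any decomposition $\fa=\fa_1\oplus\dots\oplus\fa_d$, the map
\begin{equation}\label{eq:product}
\fa_1\times\dots\times\fa_d\to\exp\fa,\qquad(y_i)\mapsto\exp(y_1)\cdots\exp(y_d)
\end{equation}
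is a measure-preserving bijection.

\begin{lm}\label{lm:intertwining}
Let $\fa,\fa'$ be small. Suppose that $\exp(y)\mapsto\psi(\langle Y,y\rangle)$ and $\exp(y)\mapsto\psi(\langle Y',y\rangle)$ are characters of $\exp\fa$ and $\exp\fa'$, with idempotents $f$ and $f'$. For $g\in G$, we have $fgf'\neq0$ if and only if $Y+\fa^\vee$ meets $g(Y'+\fa'^\vee)$.
\end{lm}

\begin{proof}
We have $fgf'\ne0$ exactly when the first character agrees with the $g$-conjugate of the second on $\exp(\fa\cap g\fa')$. This says that $Y-gY'$ lies in $(\fa\cap g\fa')^\vee=\fa^\vee+g\fa'^\vee$.
\end{proof}

Let $T_0$ be a maximal split torus, let $\mathbf x$ be a special vertex of its apartment, and let $K_{\mathbf x}$ be the maximal compact subgroup of $G$ fixing $\mathbf x$. A \emph{good lattice} is a lattice $\Lambda_G=\Lambda_\fz\oplus\Lambda'$, where $\Lambda_\fz\subset\fz$ is any lattice and $\Lambda'\subset[\fg,\fg]$ is the Lie algebra of the parahoric model of the adjoint group at $\mathbf x$. Both $\Lambda_G$ and $\Lambda_G^\vee$ are stable under $K_{\mathbf x}$ and graded by the weights of $T_0$. We will use the Iwasawa and Cartan decompositions with respect to $K_{\mathbf x}$ \cite[3.3]{Tits}. The following lemma goes back to \cite{Bernstein}. What matters for us is that $\Omega$ does not depend on $i$.

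\begin{lm}\label{lm:generation}
Let $f_i$ be the idempotent of the trivial character of $\exp(\varpi^i\Lambda_G)$. There is a compact set $\Omega\subset G$ such that, for all large $i$, the elements $f_igf_i$ with $g\in\Omega$ generate the algebra $f_i\cH(G)f_i$.
\end{lm}

\begin{proof}
Write $\Lambda_G=\Lambda^+\oplus\Lambda^0\oplus\Lambda^-$ according to a choice of positive roots. We have $G=K_{\mathbf x}\Sigma K_{\mathbf x}$, where $\Sigma$ is the monoid of dominant elements in the centralizer of $T_0$. It is generated by $\Sigma\cap K_{\mathbf x}$ and a finite set $\Sigma_0$. Each $z\in\Sigma$ satisfies $z\Lambda^+\subset\Lambda^+$, $z\Lambda^0=\Lambda^0$ and $z^{-1}\Lambda^-\subset\Lambda^-$. So \eqref{eq:product} gives $f_izf_iz'f_i=f_izz'f_i$ for $z,z'\in\Sigma$. As $K_{\mathbf x}$ commutes with $f_i$, we may take $\Omega=K_{\mathbf x}\cup\Sigma_0$.
\end{proof}

\subsection{Slices}\label{sec:slices}
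Let $X\in\fg$ be semisimple with centralizer $M$. Then $\fg=\fm\oplus W$, where $W=\fm^\perp=[X,\fg]$, and
\[
\beta(w,w')=\langle X,[w,w']\rangle
\]
is an $M$-invariant symplectic form on $W$. Write $Q^\perp$ for the $\beta$-dual of a lattice $Q\subset W$. Choose a good lattice $\Lambda_M\subset\fm$ and a lattice $\Lambda_W=\Lambda_W^\perp$, and put $\Lambda=\Lambda_M\oplus\Lambda_W$. Then $\Lambda^\vee=\Lambda_M^\vee\oplus[X,\Lambda_W]$. For $b\ge0$ put
\[
C_M=X+\varpi^b\Lambda_M^\vee,\qquad C=X+\varpi^b\Lambda^\vee,\qquad \cC_M=M\cdot C_M,\qquad\cC=G\cdot C.
\]

\begin{lm}\label{lm:slice}
The following hold for all large $b$.
\begin{itemize}
\item[(i)] If $g\in G$ and $gC_M$ meets $C_M$, then $g\in M$.
\item[(ii)] For $i\ge b$ we have $\exp(\varpi^i\Lambda_W)\cdot C_M=C_M+\varpi^i[X,\Lambda_W]$. In particular, $\cC=G\cdot C_M$.
\item[(iii)] If $w,w'\in\varpi^b\Lambda_W$ and $m\in M$ satisfy $\exp(w)X=m\exp(w')X$, then $w=mw'$.
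\item[(iv)] The set $\cC$ is closed in $\fg$.
\end{itemize}
\end{lm}

\begin{proof}
(i): Let $U_X$ be the set of $Z\in\fm$ such that $\sr(Z)$ is less than the distance between any two distinct eigenvalues of $X$. For $Z\in U_X$, one recovers $X$ from $X+Z$ as the matrix which acts on each generalized eigenspace of $X+Z$ by the nearest eigenvalue of $X$. This rule commutes with conjugation, and $C_M\subset X+U_X$ for large $b$.

(ii): For $w\in\varpi^i\Lambda_W$ and $Z\in\varpi^b\Lambda_M^\vee$ we have $\exp(w)(X+Z)=X+Z-[X,w]+\cdots$. The omitted terms form a convergent power series in the coordinates of $(\varpi^{-i}w,\varpi^{-b}Z)$, with coefficients in $\varpi^{i+b-c}\Lambda^\vee$. For $b>c$ this lattice lies in $\varpi(\varpi^b\Lambda_M^\vee\oplus\varpi^i[X,\Lambda_W])$, so Hensel's lemma applies.

(iii): Let $F(w)$ be the $W$-component of $\exp(w)X$. The power series $F$ has no constant term, its linear term is invertible, and its homogeneous terms are $M$-equivariant. Its inverse has the same properties and converges near $0$. Both $F(w)$ and $F(w')$ are near $0$, so we may apply the inverse term by term to $F(w)=mF(w')$.

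(iv): Let $Y_i\in\cC$ converge to $Y$. Choose $Y_i'\in C_M$ conjugate to $Y_i$. We may assume that $Y_i'$ converges to some $Y'=X+Z\in C_M$. By (ii) for $Y_s$ and by \eqref{eq:JM}, the set $G\cdot(Y_s+U_{Y_s})$ is a neighbourhood of $Y$, and likewise for $Y'$. Since $Y$ and $Y'$ have the same eigenvalues, the rule in (i) is the same for $Y_s$ and $Y_s'$. Applying it to $Y_i$ and $Y_i'$ for large $i$, we see that $Y_s$ is $G$-conjugate to $Y_s'=X+Z_s$.

Now take a cocharacter $\nu$ of $M$ as in \eqref{eq:JM} for $Z$. We use the groups $T_0$ and $K_{\mathbf x}$ attached to $\Lambda_M$. By the Iwasawa decomposition, after conjugating $Z$ by $K_{\mathbf x}$ we may assume that $\nu=g\nu_0g^{-1}$, where $\nu_0$ is a cocharacter of $T_0$ and $g$ lies in the parabolic subgroup defined by $\nu_0$. Then $Z_s$ is $M$-conjugate to $\lim_{t\to0}\nu_0(t)Z$. This limit is a weight component of $Z$, so it lies in $\varpi^b\Lambda_M^\vee$. Thus $Y_s\in\cC$, and $Y\in\cC$ because $\cC$ is open.
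\end{proof}

\subsection{The idempotents $\eps_n(D)$}\label{sec:idempotents}
For $Y\in\fg$ put $\chi_Y(\exp y)=\psi(\varpi^{-2n}\langle Y,y\rangle)$. Fix any lattice $\Lambda$ and a compact set $D_0\subset\fg$. By the Campbell--Hausdorff formula there is $c\ge0$ such that $\chi_Y$ is a character of $\exp(\varpi^{n+c}\Lambda)$ for all $Y\in D_0$. This character determines, and is determined by, the coset $Y+\varpi^{n-c}\Lambda^\vee$. We call such cosets \emph{cells}.

If $D\subset D_0$ is a union of cells, let $\eps_n(D)$ be the sum of the idempotents of the corresponding characters. This applies to any fixed compact open set $D$. By Fourier inversion, $\eps_n(D)$ is the image under $y\mapsto\exp(\varpi^{2n}y)$ of the Fourier transform of the indicator function of $D$, viewed as a measure on $\fg$. So it does not depend on $\Lambda$ or $c$. We write $\eps_n^M$ for the same construction in $M$.

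\begin{lm}\label{lm:calculus}
Let $D,D'\subset\fg$ be compact and open.
\begin{itemize}
\item[(i)] The element $\eps_n(D)$ is a self-adjoint idempotent. It is additive and $G$-equivariant in $D$, and we have $\eps_n(D)\eps_n(D')=\eps_n(D\cap D')$ and $\eps_n(\varpi^2D)=\eps_{n-1}(D)$.
\item[(ii)] The element $\eps_n(Y+\varpi^B\Lambda^\vee)$ is the idempotent of the character $\chi_Y$ of $\exp(\varpi^{2n-B}\Lambda)$.
\item[(iii)] For all large $n,N$ and all $g\in G$, if $\eps_n(D)g\eps_N(D')\ne0$, then $\varpi^{-2n}D$ meets $\varpi^{-2N}gD'$.
\item[(iv)] If $D\subset G\cdot D'$, then $\eps_n(D)\preceq\eps_n(D')$.
\end{itemize}
\end{lm}

\begin{proof}
Parts (i) and (ii) follow from the two descriptions of $\eps_n$. Part (iii) is Lemma \ref{lm:intertwining} applied to cells. For (iv), cut $D$ into finitely many compact open sets, each contained in a conjugate of $D'$.
\end{proof}

\begin{Def}
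A \emph{domain} is a closed subset of $\fg$ of the form $\cD=G\cdot D$ with $D$ compact and open. Let $\cH_n(\cD)$ be the two-sided ideal generated by $\eps_n(D)$. Let $\Rep_n(G,\cD)$ be the category of representations $V$ generated by $\eps_n(D)V$.
\end{Def}

By Lemma \ref{lm:calculus}(iv), the choice of $D$ is irrelevant for large $n$. Finite unions, intersections and differences of domains are domains. By Lemma \ref{lm:slice}(iv), the sets $\cC$ and $G\cdot\Lambda_G^\vee$ are domains for $G$, and $\cC_M$ is a domain for $M$.

\begin{prop}\label{prop:factor}
Let $\cD=G\cdot D$ be a domain and let $f=\eps_n(D)$. Then $\Rep_n(G,\cD)$ is a direct factor of $\Rep(G)$. Every vector $v$ in an object of this factor satisfies $v=\sum_ix_ifx_i^*v$ for some $x_i\in\cH(G)$. Finite disjoint unions of domains correspond to products of categories.
\end{prop}

\begin{proof}
By \eqref{eq:JM} and compactness, finitely many conjugates of $\varpi^2\Lambda^\vee$ cover the nilpotent elements of $\Lambda^\vee$. Let $\Delta$ be the complement of their union in $\Lambda^\vee$. Then $\sr$ has a positive lower bound on $\Delta$, and for all large $N$,
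\[
\eps_N(\Lambda^\vee)-\eps_N(\Delta)\preceq\eps_{N-1}(\Lambda^\vee).
\]
Choose $a\ge0$ such that $\sr$ is smaller than this bound on $\varpi^{2a}\cD$. Let $\mathcal I$ be the ideal generated by $\eps_n(\varpi^{-2a}\Lambda^\vee\sm\cD)$ and by the $\eps_N(\Delta)$ with $N>n+a$. By Lemma \ref{lm:calculus}(iii), the ideals $\mathcal I$ and $\cH_n(\cD)$ annihilate each other.

Modulo $\mathcal I$, the idempotent $\eps_{n+a}(\Lambda^\vee)$ equals $\eps_n(\varpi^{-2a}\Lambda^\vee\cap\cD)\preceq f$. By induction, each $\eps_N(\Lambda^\vee)$ with $N\ge n+a$ is congruent modulo $\mathcal I$ to a sum $\sum_i x_ifx_i^*$. These $\eps_N(\Lambda^\vee)$ are the idempotents of a basis of open subgroups. Hence $\cH(G)=\cH_n(\cD)\oplus\mathcal I$, and the first two claims follow. The last one follows from Lemma \ref{lm:calculus}(i) and (iii).
\end{proof}

If $f$ is any idempotent generating the ideal $\cH_n(\cD)$, then $\cH(G)f$ is a finitely generated projective generator of $\Rep_n(G,\cD)$. So $V\mapsto fV$ identifies this category with the category of $f\cH(G)f$-modules.

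For $Y\in\fz$, the function $\chi_Y$ comes from a character of a fixed open subgroup of the torus $G/G_{\rm der}$. Extending that character, we obtain a character $\phi_{Y,n}$ of $G$ with values in the roots of unity. We take $\phi_{0,n}=1$. Then
\begin{equation}\label{eq:twist}
\Rep_n(G,Y+\cD)=\phi_{Y,n}\otimes\Rep_n(G,\cD).
\end{equation}

\subsection{The Weil representation}\label{sec:weil}
We return to the notation of Section \ref{sec:slices}. Let $S$ be the Schr\"odinger model for $(W,\beta,\psi)$, realized on $R$-valued functions. It carries operators $\rho(w)$, $w\in W$, with
\begin{equation}\label{eq:heis}
\rho(w)\rho(w')=\psi(\tfrac12\beta(w,w'))\,\rho(w+w').
\end{equation}

\begin{lm}\label{lm:weil}
There is a smooth representation $\omega$ of $M$ on $S$, unitary on $S\otimes\bC$, such that $\omega(m)\rho(w)\omega(m)^{-1}=\rho(mw)$.
\end{lm}

\begin{proof}
The operator $\ad X$ on $W$ is semisimple, invertible and skew-adjoint for $\beta$. Its centralizer in $\mathrm{Sp}(W)$ is therefore a product of general linear groups and unitary groups over finite extensions of $k$, and $M$ acts through this product. A general linear factor acts on functions on a stable Lagrangian in the usual way. Over a unitary factor the metaplectic $\bC^\times$-extension splits, by \cite[Chapitre 3, I.1]{MVW} or \cite{Kudla}. Rao's unitary operators \cite{Rao} preserve $R$-valued functions, and their cocycle takes values in $\mu_8$. Smooth characters of unitary groups have finite order, so the splitting differs from these operators by roots of unity.
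\end{proof}

Fix such an $\omega$. Put $L=2\Lambda_W$ and $P=L^\perp=\frac12\Lambda_W$. For a lattice $L'$ with $\beta(L',L')\subset2\cO$, let $e_{L'}=\int_{L'}\rho(l)\,dl$ be the projector onto the $L'$-invariants. The module $S^L$ is free of rank $[P:L]^{1/2}$, which is $1$ unless $p=2$. Put $E=\End_R(S^L)$. This algebra has the basis $\rho(w)e_L$, where $w$ runs over representatives of $P/L$. For a lattice $Q\supset P$, relation \eqref{eq:heis} and orthogonality of characters give
\begin{equation}\label{eq:partition}
\sum_{w\in Q/P}\rho(w)\,e_L\,\rho(-w)=e_{Q^\perp}.
\end{equation}
The same identity holds for any family of operators indexed by $Q$ which satisfies \eqref{eq:heis}.

For $m\in M$ put $A_m=e_L\omega(m)e_L\in E$. Give $\Lambda_W$ volume one for the moment. The standard formula $\Tr\rho(F)=F(0)$ for $F\in C_c^\infty(W)$ shows that
\[
\Tr(A_mA_{m^{-1}})=\Tr(e_Le_{mL})=\vol(L\cap mL)/\vol(L)^2.
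\]
This is a power of $q$, hence a unit in $R$. As $E$ is a matrix algebra, we conclude that
\begin{equation}\label{eq:full}
EA_mE=E\qquad\text{for all }m\in M.
\end{equation}

\section{The algebra $e\cH(G)e$}\label{sec:hecke}

We keep $X$, $M$, $\Lambda$ and $\omega$ as in Sections \ref{sec:slices} and \ref{sec:weil}. The integer $b$ is large in terms of these data, and $n$ is large in terms of $b$.

\subsection{Definition of $e$}
Put $u(w)=\exp(\varpi^nw)$ for $w$ in any fixed lattice of $W$, and more generally whenever the exponential is defined. Let
\[
K=\exp(\varpi^{2n-b}\Lambda_M),\qquad\fj=\varpi^{2n-b}\Lambda_M\oplus\varpi^nL,\qquad\fj^+=\varpi^{2n-b}\Lambda_M\oplus\varpi^nP.
\]
We have $[\fj^+,\fj^+]\subset\varpi^{2n-c}\Lambda\subset p^2\fj$. So both lattices are small, and $J=\exp\fj$ is normal in $J^+=\exp\fj^+$. By \eqref{eq:product} we have $J^+=u(P)K=Ku(P)$.

The quantity $\langle X,[y,y']\rangle$ depends only on the $W$-components of $y$ and $y'$, and the Campbell--Hausdorff terms of degree at least three on $\fj^+$ lie in $\varpi^{3n-c}\Lambda$. Since $\frac12\beta(L,L)$ and $\beta(P,L)$ lie in $\cO$, it follows that $\chi=\chi_X$ is a character of $J$ which is fixed by $J^+$. Let $e\in\cH(G)$ be its idempotent, and let $e_K=\eps_n^M(C_M)\in\cH(M)$ be the idempotent of $\chi|_K$. By \eqref{eq:product},
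\begin{equation}\label{eq:e}
e=e_K\int_Lu(l)\,dl=\eps_n(C)\int_Lu(l)\,dl.
\end{equation}
Put $\cH_M=e_K\cH(M)e_K$ and $[m]=e_Kme_K$. The character $\chi|_K$ extends to the character $\phi_{X,n}$ of $M$. So the elements $[m]$, for representatives $m$ of $K\backslash M/K$, form a basis of $\cH_M$.

\begin{thm}\label{thm:hecke}
There is an isomorphism of $R$-algebras $\Psi\colon E\otimes\cH_M\to e\cH(G)e$ such that
\[
\Psi(\rho(w)e_L\otimes e_K)=u(w)e\quad(w\in P),\qquad\Psi(A_m\otimes[m])=eme\quad(m\in M).
\]
It commutes with $*$.
\end{thm}

We construct $\Psi$ as a linear bijection in Section \ref{sec:cosets} and prove that it is multiplicative in Section \ref{sec:mult}.

\subsection{Commutation relations}

\begin{lm}\label{lm:heis}
For every lattice $Q\subset W$ there is an integer $B(Q)$ with the following property. Let $B\ge B(Q)$, let $Y\in X+\Lambda^\vee$, and put $f=\eps_n(Y+\varpi^B\Lambda^\vee)$. Then for $w,w'\in Q$ the element $u(w)$ commutes with $f$, and
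\[
u(w)u(w')f=\psi(\tfrac12\langle Y,[w,w']\rangle)\,u(w+w')f.
\]
\end{lm}

\begin{proof}
Choose $B(Q)$ with $\frac12[Q,Q]\subset\varpi^{-B(Q)}\Lambda$. The logarithm of $u(w+w')^{-1}u(w)u(w')$ is congruent to $\frac12\varpi^{2n}[w,w']$ modulo $\varpi^{3n-c}\Lambda$. Conjugation by $u(w)$ is trivial on $\varpi^{2n-B}\Lambda$ modulo $\varpi^{3n-B-c}\Lambda$. Now use Lemma \ref{lm:calculus}(ii).
\end{proof}

Take $Y=X$ and $B=b\ge B(P)$. Then the elements $u(w)e=eu(w)$, $w\in P$, satisfy \eqref{eq:heis}, and $u(l)e=e$ for $l\in L$. So $\rho(w)e_L\mapsto u(w)e$ defines an algebra homomorphism $E\to e\cH(G)e$. We use it to regard $e\cH(G)e$ as an $E$-bimodule.

\begin{lm}\label{lm:refine}
We have $e\preceq\eps_n(C)\preceq e$. In particular, $e$ generates the ideal $\cH_n(\cC)$.
\end{lm}

\begin{proof}
The first relation follows from \eqref{eq:e}. For the second, form cells with respect to $\Lambda$ and $D_0=X+\Lambda^\vee$. Choose the constant $c$ of Section \ref{sec:idempotents} so large that $Q=\varpi^{-c}\Lambda_W$ contains $P$. It is independent of $b$, so we may assume that $b\ge B(Q)$.

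The group generated by $\exp(\varpi^b\Lambda_W)$ permutes the cells of $C$. By Lemma \ref{lm:slice}(ii), each of them is conjugate to a cell which meets $C_M$. The idempotent $f$ of such a cell is fixed by $u(Q^\perp)$, because $\langle\fm,W\rangle=0$. Lemma \ref{lm:heis} and \eqref{eq:partition} now give
\[
f\preceq\eps_n(C)\int_{Q^\perp}u(l)\,dl=\sum_{w\in Q/P}u(w)\,e\,u(w)^{-1}\preceq e.\qedhere
\]
\end{proof}

\subsection{Double cosets}\label{sec:cosets}
For $m\in M$, let $\mathcal B_m$ be the $E$-bimodule generated by $eme$.

\begin{lm}\label{lm:support}
We have $e\cH(G)e=\bigoplus_{m\in K\backslash M/K}\mathcal B_m$.
\end{lm}

\begin{proof}
The left side is spanned by the elements $ege$ with $g\in G$. By Lemma \ref{lm:slice}(ii),
\[
X+\varpi^{2n}\fj^\vee=C_M+\varpi^n[X,P]=u(P)\cdot C_M.
\]
If $ege\ne0$, then this set meets its $g$-conjugate by Lemma \ref{lm:intertwining}. Lemma \ref{lm:slice}(i) then gives $g\in u(P)Mu(P)$. So the $\mathcal B_m$ span.

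Elements of $\mathcal B_m$ are supported on $J^+mJ^+$, so it remains to show that $J^+mJ^+\cap M=KmK$. If $m'$ lies in the left side, then $m'u(w')=u(w)m_1$ with $w,w'\in P$ and $m_1\in KmK$. Apply both sides to $X$. By Lemma \ref{lm:slice}(iii) we get $w=m'w'$. Hence $m'u(w')=u(w)m'$, and $m'=m_1$.
\end{proof}

\begin{lm}\label{lm:bimodule}
For every $m\in M$ there is a unique isomorphism of $E$-bimodules $E\to\mathcal B_m$ sending $A_m$ to $eme$.
\end{lm}

\begin{proof}
Let $\mathcal U$ be the $E$-bimodule over $R$ with one generator $x$ and the relations
\[
\rho(mw)\,x=x\,\rho(w)\qquad(w\in P\cap m^{-1}P).
\]
Both $A_m$ and $eme$ satisfy these relations. So $\mathcal U$ maps onto $\mathcal B_m$, and it maps onto $E$ by \eqref{eq:full}.

The module $\mathcal U$ is spanned by the elements $\rho(w_1)x\rho(w_2)$. Up to a root of unity, such an element depends only on the class of $(w_1,w_2)$ in $(P/L)^2$ modulo the subgroup of pairs $(mw,-w)$. Since $L=4P$, this subgroup has order $[P\cap m^{-1}P:L\cap m^{-1}L]=[P:L]$. Thus $\mathcal U$ is spanned by $[P:L]$ elements. As $E$ is free of this rank, $\mathcal U\to E$ is an isomorphism.

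The kernel of the resulting surjection $E\to\mathcal B_m$ is a two-sided ideal of $E$, so it is generated by an ideal of $R$. That ideal is zero, because $\cH(G)$ is torsion-free and $eme\ne0$ by Lemma \ref{lm:intertwining}.
\end{proof}

The module $S^L$ does not depend on $n$ and $\omega$ is smooth, so $K$ acts trivially on $S^L$. Hence $A_m$ depends only on $KmK$. The elements $[m]$ and $eme$ transform by $\chi$ under left and right translation of $m$ by $K$. Lemmas \ref{lm:support} and \ref{lm:bimodule} therefore give a unique isomorphism of $E$-bimodules
\[
\Psi\colon E\otimes\cH_M\to e\cH(G)e\qquad\text{with}\qquad\Psi(A_m\otimes[m])=eme\quad\text{for all }m\in M.
\]

\subsection{Multiplicativity}\label{sec:mult}
In this section the next lemma is used with $v=u$ and $\xi=e$. The general case is needed in Section \ref{sec:traces}. No bound on $m$ is imposed.

\begin{lm}\label{lm:key}
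Let $m\in M$, let $Q\supset P$ be a lattice, and let $\xi\in e\cH(G)$. Let $v\colon Q\to G$ be a map such that
\begin{itemize}
\item[(a)] $v(mw)=mv(w)m^{-1}$ whenever $w,mw\in Q$;
\item[(b)] $v(w)e=ev(w)=u(w)e$ for $w\in P$;
\item[(c)] $v(w)v(w')\xi=\psi(\frac12\beta(w,w'))v(w+w')\xi$ for $w,w'\in Q$.
\end{itemize}
Then $e\,m\,v(w)\,\xi=\Psi\bigl(e_L\omega(m)\rho(w)e_L\otimes[m]\bigr)\,\xi$ for all $w\in Q$.
\end{lm}

\begin{proof}
\emph{Case: $w\in m^{-1}P+P$.} Write $w=w_1+w_2$ with $mw_1,w_2\in P$. Then $w_1\in Q$. With $\lambda=\psi(-\frac12\beta(w_1,w_2))$ we have
\[
emv(w)\xi=\lambda\,u(mw_1)\,eme\,u(w_2)\,\xi,\qquad e_L\omega(m)\rho(w)e_L=\lambda\,\rho(mw_1)A_m\rho(w_2).
\]
The claim follows because $\Psi$ is a map of bimodules.

\medskip
\noindent\emph{Case: $w\notin m^{-1}P+P$.} This lattice is $(L\cap m^{-1}L)^\perp$, so there is $l\in L\cap m^{-1}L$ with $\psi(\beta(l,w))\ne1$. We have $emv(l)=em$ and $v(l)\xi=\xi$. Hence
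\[
emv(w)\xi=emv(l)v(w)\xi=\psi(\beta(l,w))\,emv(w)\xi,
\]
and this element vanishes. The same argument shows that $e_L\omega(m)\rho(w)e_L=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hecke}]
Let $\Omega\subset M$ be the set given by Lemma \ref{lm:generation} for $\Lambda_M$. Twisting by $\phi_{X,n}$, we see that the $[m']$ with $m'\in\Omega$ generate $\cH_M$. Choose a lattice $Q\supset P$ containing $m'^{-1}P$ for all $m'\in\Omega$. It is independent of $b$ and $n$, so we may assume that $b\ge B(Q)$. By Lemma \ref{lm:heis}, the hypotheses of Lemma \ref{lm:key} then hold with $v=u$ and $\xi=e$, for every element of $M$.

Let $m\in M$, $w\in P$ and $m'\in\Omega$. Expanding the middle idempotent by \eqref{eq:e}, we obtain
\begin{align*}
eme\cdot u(w)\cdot em'e
&=\int_K\int_L\chi(j)^{-1}\,e\,mjm'\,u(m'^{-1}l)\,u(m'^{-1}w)\,e\;dl\,dj\\
&=\int_K\int_L\chi(j)^{-1}\,\Psi\bigl(e_L\omega(mjm')\rho(m'^{-1}l)\rho(m'^{-1}w)e_L\otimes[mjm']\bigr)\,dl\,dj\\
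&=\int_K\chi(j)^{-1}\,\Psi\bigl(e_L\omega(mj)e_L\rho(w)\omega(m')e_L\otimes[mjm']\bigr)\,dj\\
&=\Psi\bigl(A_m\rho(w)A_{m'}\otimes[m][m']\bigr).
\end{align*}
By \eqref{eq:full} and bilinearity over $E$, this shows that $\Psi(x)\Psi(y)=\Psi(xy)$ for all $x$ and all $y\in E\otimes[m']$. Such elements $y$ generate the algebra, so $\Psi$ is multiplicative. Compatibility with $*$ holds on the generators, since $A_m^*=A_{m^{-1}}$ and $\rho(w)^*=\rho(-w)$.
\end{proof}

\begin{lm}\label{lm:local}
Let $Y\in C_M$ and $B\ge b$. Put $f=\eps_n(Y+\varpi^B\Lambda^\vee)$ and $f_M=\eps_n^M(Y+\varpi^B\Lambda_M^\vee)$. Then $\Psi(1\otimes f_M)=fe=ef$.
\end{lm}

\begin{proof}
The group $\exp(\varpi^{2n-B}\Lambda_M)$ acts trivially on $S^L$ and commutes with $e$. So $\Psi(1\otimes f_M)=f_Me=ef_M$. The elements of $\exp(\varpi^{2n-B}\Lambda_W)$ fix $e$, and $\chi_Y$ is trivial on them. By \eqref{eq:product}, it follows that $fe=f_Me$ and $ef=ef_M$.
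\end{proof}

\section{Representations of $G$}

\subsection{The functor $I_M^G$}
By Proposition \ref{prop:factor} and Lemma \ref{lm:refine}, the categories $\Rep_n(M,\cC_M)$ and $\Rep_n(G,\cC)$ are the module categories of $\cH_M$ and $e\cH(G)e$.

\begin{Def}
For $\sigma$ in $\Rep_n(M,\cC_M)$ we set
\[
I_M^G(\sigma)=\cH(G)e\otimes_{e\cH(G)e}\bigl(S^L\otimes_Re_K\sigma\bigr),
\]
where $e\cH(G)e$ acts on the second factor through $\Psi^{-1}$.
\end{Def}

Formal degrees are taken with respect to the Haar measures on $G$ and $M$ which correspond under $\exp$ to the self-dual measures on $\fg$ and $\fm$.

\begin{thm}\label{thm:functor}
The functor $I_M^G$ is an equivalence $\Rep_n(M,\cC_M)\to\Rep_n(G,\cC)$. For a domain $\cD\subset\cC$ and $n$ large in terms of $\cD$, it restricts to an equivalence $\Rep_n(M,\cD\cap\cC_M)\to\Rep_n(G,\cD)$. If $\sigma$ is an irreducible complex representation and $\pi=I_M^G(\sigma)$, then the following hold.
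\begin{itemize}
\item[(i)] $\pi$ is unitary if and only if $\sigma$ is.
\item[(ii)] $\pi$ is supercuspidal if and only if $M$ is elliptic and $\sigma$ is supercuspidal.
\item[(iii)] Suppose that $Z(G)$ is compact. Then $\pi$ is square-integrable if and only if $M$ is elliptic and $\sigma$ is square-integrable. In this case $d(\pi)=\kappa\,d(\sigma)$, where $\kappa=q^{n\dim W}|\det(\ad X|W)|^{1/2}$.
\end{itemize}
\end{thm}

\begin{proof}
The first claim follows from Theorem \ref{thm:hecke}, since $E=\End_R(S^L)$. For the second, write $\cD\cap C_M$ as a finite union of cosets $Y+\varpi^B\Lambda_M^\vee$ with $Y+\varpi^B\Lambda^\vee\subset\cD$. By Lemma \ref{lm:local}, the element $\Psi(1\otimes\eps_n^M(\cD\cap C_M))$ lies in $\cH_n(\cD)$. So $I_M^G$ maps $\Rep_n(M,\cD\cap\cC_M)$ into $\Rep_n(G,\cD)$. The same holds for $\cC\sm\cD$. On both sides the whole category is the product of these two parts, and the claim follows.

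(i): As $\Psi$ commutes with $*$, the module $e\pi$ has an invariant inner product if and only if $e_K\sigma$ has one. Such an inner product on $e\pi$ extends to an invariant Hermitian form on $\pi$, given by $(x\otimes v,x'\otimes v')=(x'^*xv,v')$. By Proposition \ref{prop:factor} and Lemma \ref{lm:refine}, every $v\in\pi$ can be written as $\sum_i x_iex_i^*v$. Hence $(v,v)=\sum_i(ex_i^*v,ex_i^*v)$, and the form is positive definite. The same argument applies to $\sigma$.

(ii): The representation $\pi$ is supercuspidal if and only if $\{g:\pi(ege)\ne0\}$ is compact modulo $Z(G)$. This set equals $u(P)\{m:\sigma([m])\ne0\}u(P)$, and its middle factor contains $Z(M)$. The claim follows.

(iii): Let $\tau_G(x)$ be the density at $1$ of the measure $x$. Then
\[
\tau_G(\Psi(A\otimes x))=\kappa\,\Tr(A)\,\tau_M(x)\qquad(A\in E,\ x\in\cH_M).
\]
Indeed, both sides vanish on $E\otimes[m]$ for $m\notin K$, and on $\rho(w)e_L\otimes e_K$ for $w\in P\sm L$. On the unit element the identity says that $\vol(\varpi^nL)^{-1}=\kappa[P:L]^{1/2}$ for the self-dual measure on $W$. This holds because $\vol(L)[P:L]^{1/2}=\vol(\Lambda_W)=|\det(\ad X|W)|^{-1/2}$.

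Now $\pi$ is square-integrable if and only if $\theta_\pi(g)=\Tr\pi(ege)$ lies in $L^2(G)$, and then $\|\theta_\pi\|^2=\dim(e\pi)/d(\pi)$. The number $\|\theta_\pi\|$ is the norm of the linear form $\Tr\pi$ on $e\cH(G)e\otimes\bC$ with respect to $\tau_G(xx^*)^{1/2}$; compare \cite{BHK}. Defining $\theta_\sigma$ in the same way, we obtain
\[
\|\theta_\pi\|^2=\kappa^{-1}[P:L]^{1/2}\,\|\theta_\sigma\|^2.
\]
The right side is infinite if $Z(M)$ is not compact. Since $\dim e\pi=[P:L]^{1/2}\dim e_K\sigma$, the result follows.
\end{proof}

\begin{rem}
Replacing $\omega$ by $\omega\otimes\eta$, for a character $\eta$ of $M$ of finite order, replaces $I_M^G(\sigma)$ by $I_M^G(\sigma\otimes\eta)$. This parallels the choice involved in an embedding ${}^LM\to{}^LG$. \hfill$\Diamond$
\end{rem}

\subsection{Exhaustion}
For each semisimple $X$ we now fix $\Lambda$, $\omega$ and a sufficiently large $b$, and we write $\cC_X$ for the resulting domain. We do the same inside every twisted Levi subgroup.

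\begin{thm}\label{thm:exhaustion}
There are finitely many pairs $(M_i,\mathcal A_i)$ with the following properties.
\begin{itemize}
\item[(i)] The group $M_i$ is a twisted Levi subgroup of $G$, and $\mathcal A_i$ is a direct factor of $\Rep(M_i)$. There is an open pro-$p$ subgroup $K_i\subset M_i$ such that every object of $\mathcal A_i$ is generated by its $K_i$-fixed vectors.
\item[(ii)] The category $\Rep(G)$ is a direct product of subcategories, each of which is the image of some $\mathcal A_i$ under a composite of character twists and equivalences from Theorem \ref{thm:functor}. The latter are taken along a strictly increasing chain of twisted Levi subgroups from $M_i$ to $G$.
\end{itemize}
\end{thm}

\begin{lm}\label{lm:cover}
A domain $\cD$ which does not meet $\fz$ is a finite disjoint union of domains, each of which is contained in $\cC_X$ for some non-central semisimple $X$.
\end{lm}

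\begin{proof}
Let $Y\in\cD$. By \eqref{eq:JM}, we have $Y_s\in\cD$ and $Y\in\cC_{Y_s}$. So the open invariant sets $\cC_X$ with $X$ non-central cover $\cD$. Since $\cD=G\cdot D$ with $D$ compact, finitely many of them suffice. Now take successive differences.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exhaustion}]
We use induction on the absolute semisimple rank. Let $\Lambda_G=\Lambda_\fz\oplus\Lambda'$ be a good lattice and put $\cN=G\cdot\Lambda_G^\vee$. Then
\begin{equation}\label{eq:N}
\cN=\cS\ \sqcup\bigsqcup_{Y\in\Lambda_\fz^\vee/\varpi^2\Lambda_\fz^\vee}(Y+\varpi^2\cN),
\end{equation}
where $\cS$ is a domain which does not meet $\fz$. It is empty if $G$ is a torus. By Lemma \ref{lm:cover}, write $\cS=\bigsqcup_j\cD_j$ with $\cD_j\subset\cC_{X_j}$, where the centralizer $G_j$ of $X_j$ is a proper twisted Levi subgroup.

Only finitely many domains are involved, and they do not depend on $n$. So Proposition \ref{prop:factor}, Theorem \ref{thm:functor} and \eqref{eq:twist} give an integer $n_0$ such that, for all $n>n_0$,
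\[
\Rep_n(G,\cN)=\prod_jI_{G_j}^G\Rep_n(G_j,\cD_j\cap\cC_{G_j})\ \times\ \prod_Y\phi_{Y,n}\otimes\Rep_{n-1}(G,\cN).
\]
The factor with $Y=0$ is $\Rep_{n-1}(G,\cN)$ itself. The category $\Rep_n(G,\cN)$ consists of the representations generated by their $\exp(\varpi^{2n}\Lambda_G)$-fixed vectors, so the ideals $\cH_n(\cN)$ exhaust $\cH(G)$.

Iterating the displayed identity, we find that $\Rep(G)$ is a product of twists of $\Rep_{n_0}(G,\cN)$ and of twists of the categories $I_{G_j}^G\Rep_n(G_j,\cD_j\cap\cC_{G_j})$ with $n>n_0$. Apply the induction hypothesis to the finitely many groups $G_j$, and intersect the resulting decomposition of $\Rep(G_j)$ with the direct factors $\Rep_n(G_j,\cD_j\cap\cC_{G_j})$. This proves (i) and (ii) with finitely many pairs $(M_i,K_i)$.

For a given pair, each possible $\mathcal A_i$ is determined by a central idempotent of the Hecke algebra of $(M_i,K_i)$. There are only finitely many of these, even over $\bC$, because only finitely many Bernstein components have $K_i$-fixed vectors \cite{BD}.
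\end{proof}

Up to unramified twist, $\Rep_{n_0}(G,\cN)$ contains finitely many irreducible complex supercuspidal representations. Together with Theorem \ref{thm:functor}(ii), this gives the statement on supercuspidal representations made in the introduction.

\begin{cor}\label{cor:modl}
There is a constant $N(G)$ with the following property. Let $\ell\ne p$ be a prime, let $\pi$ be an irreducible smooth $\overline{\bQ}_\ell$-representation of $G$, and let $V\subset\pi$ be a $G$-stable $\overline{\bZ}_\ell$-lattice. Then $V\otimes\overline{\mathbb F}_\ell$ has length at most $N(G)$.
\end{cor}

\begin{proof}
Choose an embedding $R\to\overline{\bZ}_\ell$. By Theorem \ref{thm:exhaustion} we may replace $G$ by some $M_i$ and assume that $\pi$ lies in $\mathcal A_i$. On $\mathcal A_i$ the functor of $K_i$-invariants is exact and kills no non-zero object. So the length is at most $\dim(V^{K_i}\otimes\overline{\mathbb F}_\ell)\le\dim\pi^{K_i}$. By Bernstein's uniform admissibility theorem \cite{Bernstein}, this is bounded in terms of $(M_i,K_i)$.
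\end{proof}

\subsection{Counting discrete series}
In this section the coefficients are complex. For a twisted Levi subgroup $M$ put
\[
x_M=q^{\,2\dim Z(M)-s\dim(G/M)}.
\]

\begin{thm}\label{thm:zeta}
Let $G$ be semisimple.
\begin{itemize}
\item[(i)] The Dirichlet series $\sum_\pi d(\pi)^{-s}$, taken over the discrete series of $G$, is a finite $\bZ$-linear combination of series $a^{-s}\prod_i(1-x_{M_i})^{-1}$. Here $a>0$, and $M_1\supsetneq M_2\supsetneq\cdots$ is a possibly empty chain of proper elliptic twisted Levi subgroups.
\item[(ii)] If $G$ is absolutely almost simple with Coxeter number $h$, there are $c_1,c_2>0$ such that for large $x$,
\[
c_1x^{2/h}\le\#\{\pi:d(\pi)\le x\}\le c_2x^{2/h}.
\]
\end{itemize}
Both statements also hold if $\pi$ runs only over the supercuspidal representations.
\end{thm}

\begin{proof}
(i): For the induction we allow any $G$ with compact center. For a domain $\cD$, let $\zeta_n(G,\cD)$ be the sum of $d(\pi)^{-s}$ over the discrete series in $\Rep_n(G,\cD)$. The sum is finite, because only finitely many discrete series have vectors fixed by a given open subgroup \cite[Th\'eor\`eme VIII.1.2]{Waldspurger}. We claim that $\sum_{n\gg0}\zeta_n(G,\cD)t^n$ is a finite $\bZ$-linear combination of series
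\[
a^{-s}\,t^j\prod_i(1-x_{M_i}t)^{-1},
\]
where the $M_i$ form a strictly decreasing chain of elliptic twisted Levi subgroups, and that all $M_i$ can be taken proper if $\cD\cap\fz=\varnothing$. The claim does not depend on where the sum starts. We prove it by induction on the absolute semisimple rank.

Suppose first that $\cD\cap\fz=\varnothing$. By Lemma \ref{lm:cover} we may assume that $\cD\subset\cC_X$, where $X$ has centralizer $M\ne G$. If $M$ is not elliptic, then $\zeta_n(G,\cD)=0$. Otherwise Theorem \ref{thm:functor} gives
\[
\zeta_n(G,\cD)=|\det(\ad X|W)|^{-s/2}\,q^{-ns\dim(G/M)}\,\zeta_n(M,\cD\cap\cC_M).
\]
So the claim follows from the claim for $M$, with $t$ replaced by $q^{-s\dim(G/M)}t$.

Next, \eqref{eq:twist} gives $\zeta_n(G,Y+\varpi^{2i}\cN)=\zeta_{n-i}(G,\cN)$ for $Y\in\fz$. So \eqref{eq:N} yields
\[
\zeta_n(G,\cN)=\zeta_n(G,\cS)+x_G\,\zeta_{n-1}(G,\cN).
\]
This proves the claim for $\cN$, and hence for all the domains $Y+\varpi^{2i}\cN$. Finally, for any domain $\cD$ the set $\cD\cap\fz$ is compact. So for large $i$, the domain $\cD$ is the disjoint union of finitely many sets $Y+\varpi^{2i}\cN$ and a domain which does not meet $\fz$. The claim follows.

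If $G$ is semisimple, then $\sum_\pi d(\pi)^{-s}=\zeta_{n_0}(G,\cN)+\sum_{n>n_0}\zeta_n(G,\cS)$. We may put $t=1$ in the claim for $\cS$, because $\dim(G/M_i)>0$ for all $i$. This proves (i).

(ii): Let $r$ be the absolute rank of $G$, so that $G$ has $rh$ roots. Let $M\ne G$ have simple factors of ranks $r_j$ and Coxeter numbers $h_j$. Comparing the heights of the highest roots shows that $h_j<h$. Therefore
\[
\frac{2\dim Z(M)}{\dim(G/M)}=\frac{2(r-\sum r_j)}{rh-\sum r_jh_j}\le\frac2h,
\]
with equality only if $M$ is a torus. If $M$ is a torus, the counting function of the Dirichlet series $(1-x_M)^{-1}$ is $O(x^{2/h})$. In all other cases this series converges at $s=2/h$. A chain contains at most one torus, so (i) gives the upper bound.

For the lower bound, take $X$ whose centralizer is an elliptic maximal torus $T$. The category $\Rep_n(T,\cC_T)$ contains $[T:K]$ characters, and $[T:K]$ is a constant multiple of $q^{2nr}$. By Theorem \ref{thm:functor} they give distinct supercuspidal representations, whose formal degree is a constant multiple of $q^{nrh}$. This holds for all large $n$, which gives the lower bound.

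For supercuspidal representations the proof is the same, using Theorem \ref{thm:functor}(ii).
\end{proof}

\section{Traces of regular elements}\label{sec:traces}

The notation is that of Section \ref{sec:hecke}, and the coefficients are complex. The character $\Theta_\pi$ of an irreducible representation $\pi$ is locally constant on the regular semisimple set \cite{HC}.

Let $\gamma\in M$ be such that $\gamma-1$ is invertible on $W$. By \eqref{eq:partition},
\begin{equation}\label{eq:weilchar}
\Tr(\omega(\gamma)e_{Q^\perp})=\sum_{w\in Q/P}\Tr\bigl(e_L\omega(\gamma)\rho(-\gamma^{-1}w)\rho(w)e_L\bigr).
\end{equation}
As in the proof of Lemma \ref{lm:key}, a term vanishes unless $w-\gamma^{-1}w\in\gamma^{-1}P+P$. So \eqref{eq:weilchar} is independent of the lattice $Q$ once $Q$ is large, uniformly for $\gamma$ in a compact set. We denote this value by $\Theta_\omega(\gamma)$. It is a class function on $M$. It is the character of the Weil representation studied in \cite{Howe73,Thomas}, and it has absolute value $|\det(\gamma-1|W)|^{-1/2}$.

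\begin{thm}\label{thm:traces}
Let $\Xi$ be a compact set of regular semisimple elements of $G$, and let $n$ be large in terms of $\Xi$. Let $\sigma$ be irreducible in $\Rep_n(M,\cC_M)$ and let $\pi=I_M^G(\sigma)$. Then for all $\gamma\in\Xi$,
\[
\Theta_\pi(\gamma)=\sum_{\substack{g\in G/M\\ g^{-1}\gamma g\in M}}\Theta_\omega(g^{-1}\gamma g)\,\Theta_\sigma(g^{-1}\gamma g).
\]
\end{thm}

Both sides are class functions, so by compactness we may assume that $\Xi$ lies in a maximal torus $T$. Its Lie algebra $\ft$ is the fixed space of each $\gamma\in\Xi$. So the sum runs over the finitely many cosets $gM$ with $gX\in\ft$.

We first show that the trace is concentrated on $\ft$. The argument is of the kind used to prove local constancy of characters in \cite{AK}. For a domain $\cD$ the set $\ft\cap\cD$ is compact, since $\sr$ is a norm on $\ft$.

\begin{lm}\label{lm:localize}
Let $\cD$ be a domain and let $D$ be compact and open. For large $n$, all $\gamma\in\Xi$ and all irreducible $\pi$ in $\Rep_n(G,\cD)$,
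\[
\Tr\pi(\gamma\,\eps_n(D))=\begin{cases}0&\text{if }D\cap\ft\cap\cD=\varnothing,\\ \Theta_\pi(\gamma)&\text{if }D\supset\ft\cap\cD.\end{cases}
\]
\end{lm}

\begin{proof}
Call a compact open set $D'$ \emph{displaced} if $D'\cap\gamma D'=\varnothing$ for all $\gamma\in\Xi$. In that case $\Tr\pi(\gamma\eps_N(D'))=\Tr\pi(\eps_N(D')\gamma\eps_N(D'))=0$ for all large $N$, by Lemma \ref{lm:calculus}(iii). Every point outside $\ft$ has a displaced neighbourhood. In the first case, we can therefore cut $D$ into pieces which are displaced or disjoint from $\cD$. Each piece contributes zero.

For the second case, choose $\delta>0$ such that $\sr>\delta$ on $\ft\cap(\Lambda^\vee\sm\varpi^2\Lambda^\vee)$. Cut $\Lambda^\vee\sm\varpi^2\Lambda^\vee$ into displaced pieces and pieces on which $\sr>\delta$. Choose $a\ge0$ such that $\sr<\delta$ on $\varpi^{2a}\cD$ and $D\subset\varpi^{-2a}\Lambda^\vee$. If $D'$ is a piece of the second kind and $N>n+a$, then $\eps_N(D')$ kills $\pi$ by Lemma \ref{lm:calculus}(iii). Hence $\Tr\pi(\gamma\eps_N(\Lambda^\vee))$ is constant for $N\ge n+a$. Its limit is $\Theta_\pi(\gamma)$, so $\Theta_\pi(\gamma)=\Tr\pi(\gamma\eps_n(\varpi^{-2a}\Lambda^\vee))$. Now apply the first case to $\varpi^{-2a}\Lambda^\vee\sm D$.
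\end{proof}

\begin{prop}\label{prop:localtrace}
Suppose that $T\subset M$, and let $B$ be large in terms of $\Xi$. Let $Y\in\ft\cap C_M$, and define $f$ and $f_M$ as in Lemma \ref{lm:local}. Then for large $n$, all $\gamma\in\Xi$ and all $\sigma,\pi$ as in Theorem \ref{thm:traces},
\[
\Tr\pi(\gamma f)=\Theta_\omega(\gamma)\,\Tr\sigma(\gamma f_M).
\]
\end{prop}

\begin{proof}
Cut $Y+\varpi^B\Lambda^\vee$ into cells. By Lemma \ref{lm:intertwining}, a cell contributes to the left side only if it meets its $\gamma$-conjugate. Since $\gamma-1$ is invertible on $W$, the $W$-component of such a cell lies in $\varpi^n[X,Q]$, where $Q=\varpi^{-a}\Lambda_W$ and $a$ depends only on $\Xi$. We enlarge $a$ so that $Q$ contains $P$ and $\varpi^{-c}\Lambda_W$, and so that \eqref{eq:weilchar} equals $\Theta_\omega(\gamma)$ on $\Xi$. Averaging over $u(Q^\perp)$ selects exactly the cells whose $W$-component lies in $\varpi^n[X,Q]$. Hence
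\begin{equation}\label{eq:cutoff}
\Tr\pi(\gamma f)=\Tr\pi\Bigl(\gamma f\int_{Q^\perp}u(l)\,dl\Bigr).
\end{equation}

We now correct for the difference between $X$ and $Y$. The operator $(\ad X)^{-1}\ad Y$ on $W$ commutes with $T$ and lies in $1+\varpi^{b-c}\End(\Lambda_W)$. It is self-adjoint for $\beta$, because it transforms $\beta$ into the alternating form $\langle Y,[\cdot,\cdot]\rangle$. Let $\vartheta$ be its square root, given by the binomial series. For $b$ large, independently of $T$ and $Y$, we have $\vartheta\in1+8\varpi\End(\Lambda_W)$ and
\[
\langle Y,[w,w']\rangle=\beta(\vartheta w,\vartheta w').
\]
Put $v(w)=u(\vartheta^{-1}w)$ and $\xi=fe$. By \eqref{eq:e} and Lemma \ref{lm:local},
\[
\xi=f\int_Lv(l)\,dl=\Psi(1\otimes f_M).
\]

Let $Q'$ be a multiple of $\Lambda_W$ containing $Q+\gamma^{-1}Q$ for all $\gamma\in\Xi$, and take $B\ge B(Q')$. We check the hypotheses of Lemma \ref{lm:key} for $m=\gamma$ and the lattice $Q'$. Condition (a) holds because $\vartheta$ commutes with $\gamma$. Condition (b) holds because $\vartheta^{-1}w\equiv w$ modulo $2L$ for $w\in P$. Finally, by Lemma \ref{lm:heis} the elements $v(w)f=fv(w)$, $w\in Q'$, satisfy \eqref{eq:heis}, which gives (c).

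By \eqref{eq:partition}, the idempotent following $\gamma$ on the right of \eqref{eq:cutoff} equals $\sum_{w\in Q/P}v(w)\xi v(-w)$. Therefore
\begin{align*}
\Tr\pi(\gamma f)&=\sum_{w\in Q/P}\Tr\pi\bigl(e\,\gamma\,v(-\gamma^{-1}w)\,v(w)\,\xi\bigr)\\
&=\sum_{w\in Q/P}\Tr\pi\Bigl(\Psi\bigl(e_L\omega(\gamma)\rho(-\gamma^{-1}w)\rho(w)e_L\otimes[\gamma]f_M\bigr)\Bigr).
\end{align*}
Since $e\pi=S^L\otimes e_K\sigma$, formula \eqref{eq:weilchar} shows that this is $\Theta_\omega(\gamma)\Tr\sigma(\gamma f_M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:traces}]
By Lemma \ref{lm:slice}(i) and (ii), the domain $\cC$ is the disjoint union of the sets $g\cC_M$ for $g\in G/M$. If $g\cC_M$ meets $\ft$, then it meets $\gamma g\cC_M$, so $g^{-1}\gamma g\in M$. Thus
\[
\ft\cap\cC=\bigsqcup_{g\in G/M,\ gX\in\ft}\ft\cap g\cC_M.
\]
By Lemma \ref{lm:localize}, for large $n$ the number $\Tr\pi(\gamma\eps_n(D))$ depends only on $D\cap\ft$. It is additive in this set, and it equals $\Theta_\pi(\gamma)$ when $D\cap\ft=\ft\cap\cC$. The same holds for $\sigma$, with the domain $\cC_M$ and each of the tori $g^{-1}Tg\subset M$.

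Cut each $\ft\cap g\cC_M$ into finitely many compact open subsets of $\ft$, each contained in $gmC_M$ for some $m\in M$. After conjugating by $(gm)^{-1}$, we have $T\subset M$, and the subset lies in $\ft\cap C_M$. For large $B$ it is then a finite disjoint union of sets
\[
\ft\cap(Y+\varpi^B\Lambda^\vee)=\ft\cap(Y+\varpi^B\Lambda_M^\vee),\qquad Y\in\ft\cap C_M.
\]
Proposition \ref{prop:localtrace} applies to each of them. Summing, we find that $\ft\cap g\cC_M$ contributes $\Theta_\omega(g^{-1}\gamma g)\Theta_\sigma(g^{-1}\gamma g)$ to $\Theta_\pi(\gamma)$. Only finitely many compact open sets were used, and they were chosen independently of $n$ and $\sigma$. This proves the theorem.
\end{proof}

\end{document}
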